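\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Fill}{\operatorname{FillArea}}
\newcommand{\md}{\operatorname{md}}
\newcommand{\jac}{{\mathbf J}}
\newcommand{\CAT}{{\rm CAT}}

\begin{document}

\title{A Cartan--Hadamard theorem for the Dehn function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Dehn function, isoperimetric inequality, local-to-global principle, Gromov hyperbolicity, non-positive curvature, flat plane theorem}
\subjclass{53C23, 20F65, 49Q05}

\begin{abstract}
We show that the Euclidean isoperimetric inequality for curves, assumed only on a bounded range of scales, controls a simply connected geodesic space at all larger scales. If the Dehn function is at most $r^2/4\pi$ on a single interval $[r_0,2r_0]$ then it grows at most quadratically. If it is at most $\theta r^2/4\pi$ there for some $\theta<1$ then the space is Gromov hyperbolic. The constant $1/4\pi$ is optimal in both statements. For proper spaces, the Euclidean bound on a sufficiently long interval $[r_0,Kr_0]$ forces the Dehn function to be almost Euclidean, and geodesic triangles to be almost $\CAT(0)$, at all larger scales. We also obtain a flat plane theorem for closed Riemannian manifolds which involves no assumption on the curvature.
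\end{abstract}

\maketitle

\section{Introduction and statement of main results}

The Cartan--Hadamard theorem turns non-positive curvature on arbitrarily small scales into a global property of a simply connected space. Gromov \cite{Gro87} found a coarse counterpart for negative curvature: hyperbolicity can be recognized on a bounded range of scales, regardless of the fine structure of the space. This principle underlies algorithms which detect hyperbolicity \cite{Pap96}, the theory of random groups \cite{Oll04}, and geometric small cancellation theory \cite{DG08}, \cite{Cou13}. Its proofs lose a definite amount at each step and absorb the loss in the negativity of the curvature. They therefore give neither sharp constants nor any information at curvature zero. In this article we prove a sharp version of the principle for the Dehn function, which includes the case of curvature zero.

Let $X$ be a metric space and let $D\subset\R^2$ be the open unit disc. For a Lipschitz curve $c\colon S^1\to X$, of length $\ell(c)$, let $\Fill(c)$ be the infimum of the areas of Lipschitz maps $\overline D\to X$ extending $c$. The Dehn function of $X$ is
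$$\delta_X(r):=\sup\{\Fill(c): \ell(c)\leq r\}.$$
Throughout, area means the inscribed Riemannian area, see Section~\ref{sec:area}. It equals the usual parametrized Hausdorff area in Riemannian manifolds, in piecewise Riemannian complexes, and more generally in spaces with the property (ET) of \cite[Section 3]{Wen19}. In other spaces it can exceed the Hausdorff area, by a factor of at most $4/\pi$.

The Euclidean constant $\frac1{4\pi}$ is known to be critical at both ends of the range of scales. At the small end, a complete length space with $\delta_X(r)\leq \frac{r^2}{4\pi}$ for \emph{all} small $r$ is locally $\CAT(0)$, by theorems of Lytchak--Wenger \cite{LW18} and Stadler--Wenger \cite{SW25}. At the large end, Wenger proved that a geodesic space with $\limsup_{r\to\infty}\delta_X(r)/r^2<\frac1{4\pi}$ is Gromov hyperbolic \cite{Wen08}, and that in the case of equality the asymptotic cones of a proper geodesic space are $\CAT(0)$ \cite{Wen19}. See \cite{SW25}, \cite{IW26} for extensions. All these results assume an unbounded range of scales. Our first theorem only needs an interval $[r_0,2r_0]$.

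\begin{thm}\label{thm:octave}
There is a universal constant $C$ with the following property. Let $r_0,\theta>0$ and let $X$ be a metric space such that
\begin{equation}\label{eq:octave}
\delta_X(r)\leq \frac{\theta}{4\pi}\cdot r^2\qquad\text{for all } r\in[r_0,2r_0].
\end{equation}
Let $c$ be a closed Lipschitz curve in $X$ with $\ell(c)\geq r_0$ and $\Fill(c)<\infty$.
\begin{enumerate}
\item If $\theta<1$ then $\Fill(c)\leq \frac{Cr_0}{1-\theta}\cdot\ell(c)$.
\item If $\theta=1$ then $\Fill(c)\leq C\cdot\ell(c)^2$.
\item If $\theta>1$ then $\Fill(c)\leq C\cdot\ell(c)^2$ or $\Fill(c)\geq \frac{r_0^2}{C(\theta-1)}$.
\end{enumerate}
\end{thm}

If $X$ is geodesic and simply connected then $\Fill(c)$ is automatically finite. Such a space is thus Gromov hyperbolic in case (i) and has at most quadratic Dehn function in case (ii). The Euclidean plane shows that (i) fails for $\theta=1$. For every $\theta>1$ there are simply connected manifolds which satisfy \eqref{eq:octave} and have exponential Dehn function, see Proposition~\ref{prop:optimal}.

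Part (i) is the sharp form of Gromov's local-to-global theorem \cite[Section 6.8]{Gro87}. Gromov reached the constant $\frac1{16\pi}$ for a class of Riemannian manifolds. The frequently used combinatorial version \cite{Pap96}, \cite[Appendix A]{Oll04} has $2\cdot10^4$ in place of $4\pi$. We know of no earlier result of the type of part (ii), even for Riemannian manifolds.

Our main result says that a longer interval makes the constant in (ii) almost Euclidean.

\begin{thm}\label{thm:main}
For every $\eta>0$ there exists $K>1$ with the following property. Let $r_0>0$ and let $X$ be a proper, geodesic, simply connected metric space such that
\begin{equation}\label{eq:window}
\delta_X(r)\leq \frac{1}{4\pi}\cdot r^2\qquad\text{for all } r\in[r_0,Kr_0].
\end{equation}
Then $\delta_X(r)\leq \frac{1+\eta}{4\pi}\cdot r^2$ for all $r\geq r_0$.
\end{thm}

Thus the error does not accumulate, however many scales lie between $Kr_0$ and $r$. The results of \cite{Wen19} control geodesic triangles up to the scale at which the Dehn function is assumed to be almost Euclidean. Theorem~\ref{thm:main} removes this restriction. It yields a Cartan--Hadamard theorem for the coarse non-positive curvature of \cite{Gro01}, \cite{DG08}, in which a triangle is called $\CAT(0,\nu)$ if it satisfies the $\CAT(0)$ inequality up to the additive error $\nu$.

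\begin{cor}\label{cor:CAT}
For every $\nu>0$ there exists $K>1$ such that the following holds for every proper, geodesic, simply connected metric space $X$ satisfying \eqref{eq:window}.
\begin{enumerate}
\item Every geodesic triangle of perimeter $s\geq Kr_0$ is $\CAT(0,\nu s)$.
\item The Rips complex $P_t(X)$ is contractible for every $t\geq Kr_0$.
\item Every group acting properly discontinuously and cocompactly by isometries on $X$ is of type $F_\infty$.
\end{enumerate}
\end{cor}

Here $P_t(X)$ is the simplicial complex whose simplices are the finite subsets of $X$ of diameter at most $t$.

In the cocompact Riemannian setting we can also describe what separates cases (i) and (ii) of Theorem~\ref{thm:octave}. The next result extends the flat plane theorem for non-positively curved manifolds, see \cite[Theorem III.H.1.5]{BH99}.

\begin{thm}\label{thm:flat}
Let $X$ be the universal cover of a closed Riemannian manifold $M$ and suppose that \eqref{eq:octave} holds with $\theta=1$ for some $r_0>0$. Then $\pi_1(M)$ is hyperbolic or there is a totally geodesic isometric immersion $\R^2\to X$ whose restriction to every disc minimizes area.
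\end{thm}

In the second case $\delta_X(r)\geq\frac{r^2}{4\pi}$ for all $r$. Under the hypothesis of the theorem, strict inequality for one value of $r$ therefore implies hyperbolicity.

We do not know whether the interval in Theorem~\ref{thm:octave} can be shrunk to a point. We make no claim about $\eta=0$ in Theorem~\ref{thm:main}, nor about the Hausdorff area in spaces without property (ET).

Let us outline the proofs. Like Gromov, we parametrize an almost minimal filling conformally. Let $\mu$ be its area measure. Beckenbach and Rad\'o \cite{BR33} related the isoperimetric inequality on small circles to subharmonicity of the density of $\mu$, an idea also central to \cite{LW18}. We have no information on small circles. Instead we consider
$$H_\rho(x)=\int\Bigl(1-\frac{|x-y|^2}{\rho^2}\Bigr)_+d\mu(y),$$
whose Laplacian is bounded below by the isoperimetric deficit of the single disc $B(x,\rho)$. Near a maximum of $H_\rho$ the area of this disc is comparable to $H_\rho(x)$, with a ratio less than $4$. As $\rho$ grows from $0$, the maximum of $H_\rho$ grows continuously. By the maximum principle it cannot enter the range where \eqref{eq:octave} applies, except at the boundary. We control the boundary by attaching a collar and by measuring distances in the flat conformal metric with the same boundary length element. This proves the quadratic bound, and the Poincar\'e metric gives the linear bound in the same way. For Theorem~\ref{thm:main} the collar has to be flat. Then the isoperimetric inequality holds only approximately where the collar is attached, and a maximum at this place is ruled out by a blow-up argument which uses \cite{Wen19}.

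\medskip

The paper is organized as follows. Section~\ref{sec:prelims} contains background and the two basic properties of $H_\rho$. In Section~\ref{sec:collar} we construct conformal fillings with a collar, and in Section~\ref{sec:max} we prove Theorem~\ref{thm:octave}. Section~\ref{sec:Dido} establishes an isoperimetric inequality for curves entering a flat collar. The remaining results are proved in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prelims}

\subsection{Area and filling area}\label{sec:area}

A Lipschitz map $u$ from a planar domain to a metric space has a metric derivative $\md u_z$, which is a seminorm on $\R^2$, at almost every point $z$, see \cite{Kir94}. For a seminorm $s$ let $\jac(s)$ be the infimum of $\sqrt{\det g}$ over all inner products $g$ with $s(v)^2\leq g(v,v)$ for all $v$. The inscribed Riemannian area \cite{Iva09} of $u$ is
$$\Area(u):=\int\jac(\md u_z)\,dz.$$
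It is invariant under biLipschitz changes of variable and vanishes for maps which factor through a Lipschitz curve.

We use the following elementary facts without comment. The filling area of a curve does not depend on its Lipschitz parametrization. It does not change if a subarc $\gamma\circ a$ is replaced by $\gamma\circ a'$, where $\gamma\colon\R\to X$ is Lipschitz and $a,a'$ are real Lipschitz functions with the same endpoint values. If a Lipschitz map is given on the $1$-skeleton of a finite polygonal subdivision of a disc, then the filling area of the boundary is at most the sum of the filling areas of the boundaries of the cells. Finally, let $X$ be geodesic and simply connected with $\delta_X(r)<\infty$ for some $r>0$. Subdividing a null-homotopy shows that every closed Lipschitz curve in $X$ has finite filling area.

\subsection{Ultralimits and $\CAT(0)$-spaces}

We refer to \cite{BH99} and \cite[Section 2]{Wen19} for these notions. We need the following two results.

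\begin{thm}[{\cite[Theorem 7.1]{Wen19}}]\label{thm:Wenger}
Let $\varepsilon_n\to0$ and $R_n\to\infty$. Let $X_n$ be proper, geodesic metric spaces with $\delta_{X_n}(r)\leq\frac{1+\varepsilon_n}{4\pi}r^2+\varepsilon_n$ for all $r<R_n$. Then every ultralimit of $(X_n)$ is a $\CAT(0)$-space.
\end{thm}

The cited theorem concerns triangles of perimeter less than a fixed number, which we may take arbitrarily large. It is stated for Sobolev fillings and the Hausdorff area, and that Dehn function is at most ours.

\begin{thm}[Reshetnyak \cite{Res68}]\label{thm:Reshetnyak}
For every closed rectifiable curve $\gamma$ in a $\CAT(0)$-space $Y$ there are a compact convex set $Q\subset\R^2$, possibly a segment or a point, and a $1$-Lipschitz map $F\colon Q\to Y$ which maps the boundary curve of $Q$ to $\gamma$, preserving arc length.
\end{thm}

\subsection{A weighted mass function}\label{sec:H}

Consider the Euclidean plane or the hyperbolic plane of curvature $-1$. Let $f\geq0$ be a locally bounded Borel function and let $g$ be $f$ times the metric of the plane. Denote by $\mu$ the area measure and by $\ell_g$ the length associated with $g$. For $\rho>0$ set
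$$k_\rho(d):=\Bigl(1-\frac{d^2}{\rho^2}\Bigr)_+\qquad\text{or}\qquad k_\rho(d):=\frac{(\cosh\rho-\cosh d)_+}{\cosh\rho-1}$$
in the Euclidean and the hyperbolic case, respectively, and define
$$H_\rho(x):=\int k_\rho(d(x,y))\,d\mu(y).$$
Distances, balls and the Laplacian refer to the metric of the plane, not to $g$. The integral of the kernel over the plane is $\pi\rho^2/2$, respectively $\pi(\cosh\rho-1)$. Clearly $H_\rho(x)\leq\mu(B(x,\rho))$.

\begin{lem}\label{lem:Laplace}
The distributional Laplacian of $H_\rho$ is a locally bounded function. For almost every $x$, with $B=B(x,\rho)$, we have
$$\pi\rho^2\cdot\Delta H_\rho(x)\geq \ell_g(\partial B)^2-4\pi\mu(B)$$
in the Euclidean case, and in the hyperbolic case
$$2\pi(\cosh\rho-1)\cdot\Delta H_\rho(x)\geq \ell_g(\partial B)^2-4\pi\cosh\rho\cdot\mu(B).$$
\end{lem}

\begin{proof}
The Laplacian of the kernel consists of a smooth part inside the disc and the jump of the normal derivative on its boundary. Since $\Delta d^2=4$, respectively $\Delta\cosh d=2\cosh d$, we get
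$$\rho^2\Delta H_\rho=2\rho\int_{\partial B}f-4\int_Bf,\qquad (\cosh\rho-1)\Delta H_\rho=\sinh\rho\int_{\partial B}f-2\int_Bf\cosh d$$
in the two cases. By the Cauchy--Schwarz inequality, $\ell_g(\partial B)^2$ is at most $2\pi\rho\int_{\partial B}f$, respectively $2\pi\sinh\rho\int_{\partial B}f$.
\end{proof}

\begin{lem}\label{lem:cover}
There is a universal $\rho_1\in(0,1]$ such that the following holds for all $\rho$ in the Euclidean case and for $\rho\leq\rho_1$ in the hyperbolic case. If $H_\rho\leq b$ on $\partial B(x,\rho/2)$ then $\mu(B(x,\rho))\leq 6b$. If in addition $H_\rho(x)\geq0.99\,b$ then $\mu(B(x,\rho))\leq3.7\,b$.
\end{lem}

\begin{proof}
Both claims follow from the inequality $0.19\,\mu(B(x,\rho))+0.3\,H_\rho(x)\leq b$. It is thus enough to show that for $y\in B(x,\rho)$ the mean of $k_\rho(d(p,y))$ over $p\in\partial B(x,\rho/2)$ is at least $0.19+0.3\,k_\rho(d(x,y))$.

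In the Euclidean case we may assume $\rho=1$. Put $a=|x-y|$ and $k=1-a^2$. The mean equals
$$\frac1{2\pi}\int_{-\pi}^{\pi}\Bigl(k-\frac14+a\cos t\Bigr)_+dt\geq\max\Bigl\{k-\frac14,\ \frac k2-\frac18+\frac a\pi\Bigr\}.$$
For $a\leq0.6$ the first entry is at least $0.198+0.3k$. For $0.6\leq a\leq1$ the second entry exceeds $0.193+0.3k$, since the difference is concave in $a$ and positive at both endpoints. After rescaling by $1/\rho$, the hyperbolic metrics and kernels converge to the Euclidean ones as $\rho\to0$. Hence the margin $0.003$ gives the hyperbolic case.
\end{proof}

At a point $x$ both lemmas involve only the ball $B(x,3\rho/2)$. They therefore apply on any flat surface, wherever this ball is isometric to a Euclidean disc.

\section{Conformal fillings with a collar}\label{sec:collar}

Let $X$ be a metric space and let $c\colon\R/L\Z\to X$ be a closed curve, parametrized by arc length, with $\Fill(c)<\infty$. Let $0<T\leq L$ and let $\varphi\colon[0,T]\to[1,\infty)$ be smooth. We identify the collar $N:=(\R/L\Z)\times[0,T]$ with a planar annulus via $(s,t)\mapsto e^{2\pi(t+is)/L}$, so that $\Sigma:=D\cup N$ is a closed round disc. Define a Lipschitz $1$-form on $\Sigma$ by
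$$\alpha:=\Bigl(\int_0^t\varphi^2\Bigr)\,ds\ \text{ on } N,\qquad\alpha:=0\ \text{ on } D.$$

The first proposition is a form of Morrey's $\varepsilon$-conformality lemma, compare \cite{FW20}. Collars of a similar kind are used in \cite{Sta21}, \cite{Cre22}. By a smooth disc we mean a smoothly embedded closed disc in the interior of $\Sigma$.

\begin{prop}\label{prop:filling}
For every $\varepsilon>0$ there are a Lipschitz map $U\colon\Sigma\to X$, a smooth conformal structure on $\Sigma$, and a bounded, Borel, possibly degenerate conformal metric $g$, with area measure $\mu$, such that $U(s,t)=c(s)$ and $g=\varphi(t)^2(ds^2+dt^2)$ on $N$ and such that:
\begin{enumerate}
\item $\Fill(c)\leq\mu(D)\leq\Fill(c)+\varepsilon$.
\item Every Lipschitz curve $\sigma$ in $\Sigma$ satisfies
$$\ell(U\circ\sigma)\leq\ell_g(\sigma)-\int_{\sigma\cap N}(\varphi-1)\,|ds|.$$
\item Every smooth disc $B$ satisfies
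$$\mu(B\cap D)\leq\Fill(U|_{\partial B})+\varepsilon\qquad\text{and}\qquad\mu(B\cap N)=\int_{\partial B}\alpha.$$
\end{enumerate}
\end{prop}

\begin{proof}
On $\overline D$ let $U$ be a Lipschitz filling of $c$ of area less than $\Fill(c)+\varepsilon$. For $z\in D$ and a positive definite symmetric matrix $A$ of determinant $1$ put
$$e(z,A):=\limsup_{z'\to z}\frac{d(U(z),U(z'))^2}{\langle A(z'-z),z'-z\rangle}.$$
This is Borel in $z$, continuous in $A$, and bounded when $A$ ranges in a compact set. Moreover $\inf_Ae(z,A)=\jac(\md U_z)$ almost everywhere. Minimizing over sufficiently many terms of a dense sequence of matrices, we find a measurable field $A(z)$ with finitely many values such that
$$\int_De(z,A(z))\,dz<\Fill(c)+\varepsilon.$$
We cut off and mollify the trace-free field $\log A$. By dominated convergence we may thus assume that $A$ is smooth and is the identity near $S^1$. Extended by the identity, $A$ defines the conformal structure. Put $g:=e(z,A(z))A(z)$ on $D$.

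We have $\Area(U|_E)\leq\mu(E\cap D)$ for every Borel set $E\subset\Sigma$, so (i) holds. At almost every time, the speed of $U\circ\sigma$ is at most the $g$-speed of $\sigma$ if $\sigma$ is in $D$, and at most $|\dot s|$ if $\sigma$ is in $N$. This gives (ii). Replacing $U|_B$ by an arbitrary filling of $U|_{\partial B}$ produces a filling of $c$. Hence
$$\mu(D)-\varepsilon\leq\Fill(c)\leq\mu(D\setminus B)+\Fill(U|_{\partial B}),$$
which is the first part of (iii). The second part is Stokes' theorem.
\end{proof}

We use two collars. The \emph{flat collar} has $T=1$ and $\varphi=1$. The \emph{expanding collar} has $T=1/2000$ and $\varphi(t)=(1-1000t)^{-1}$. In this case $\varphi\leq2$ and $\alpha=\frac{\varphi-1}{1000}\,ds$, and $\mu(N)=L/1000$. The point of the expanding collar is that it preserves the isoperimetric inequality exactly.

\begin{lem}\label{lem:window}
Suppose that $X$ satisfies \eqref{eq:octave} with $r_0=\sqrt{4\pi}$ and $0.99\leq\theta\leq1.005$. Use the expanding collar and let $\varepsilon\leq0.005$. Then every smooth disc $B$ with $1.02<\mu(B)<3.95$ satisfies
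$$\mu(B)+\frac{\mu(B\cap N)}{1000}\leq\frac{\theta}{4\pi}\cdot\ell_g(\partial B)^2+\varepsilon.$$
\end{lem}

\begin{proof}
Put $l=\ell_g(\partial B)$ and $l'=\ell(U|_{\partial B})\leq l$. If $l>2r_0$ then the right hand side exceeds $3.96$ and we are done. So let $l\leq2r_0$. By Proposition~\ref{prop:filling},
$$\mu(B\cap D)\leq\delta_X(l')+\varepsilon\qquad\text{and}\qquad\mu(B\cap N)\leq\frac{l-l'}{1000}.$$
If $l'<r_0$ this gives $\mu(B)\leq\theta+\varepsilon+2r_0/1000<1.02$, which is excluded. Thus $l'\in[r_0,2r_0]$ and the left hand side is at most $\frac\theta{4\pi}l'^2+\varepsilon+\frac{l-l'}{500}$. The claim follows since $\frac\theta{4\pi}(l+l')\geq\frac12$.
\end{proof}

Next we construct a flat reference metric. Its behavior near the boundary does not depend on the conformal structure inside $D$.

\begin{prop}\label{prop:flatmetric}
There is a smooth flat metric $g_0$ in the conformal class of $\Sigma$ with the following properties.
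\begin{enumerate}
\item The area of $g_0$ is at most $L^2/4\pi$, and smoothly bounded domains in $(\Sigma,g_0)$ satisfy the Euclidean isoperimetric inequality.
\item Every open $g_0$-ball which misses $\partial\Sigma$ is isometric to a Euclidean disc.
\item For every $\eta>0$ there is $\rho_*>0$, depending only on $\eta$ and $T$, such that the points at $g_0$-distance at most $3\rho_*$ from $\partial\Sigma$ lie in $N$, and $ds^2+dt^2\leq(1+\eta)g_0$ at these points.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\chi\colon\Sigma\to\overline D$ be an orientation preserving conformal diffeomorphism onto the standard disc with $\chi(0)=0$. On $N$ it is a holomorphic function of $t+is$, with derivative $\chi'$. By reflection it extends to an injective holomorphic function on $(\R/L\Z)\times(0,2T)$. Let $v$ be the harmonic function on $\overline D$ with $v\circ\chi=-\log|\chi'|$ on $\partial\Sigma$, and put $g_0:=\chi^*(e^{2v}|dz|^2)$. Then $\partial\Sigma$ has length $L$.

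Write $e^v=|\psi'|$ with $\psi$ holomorphic. Carleman's inequality \cite{Car21}, that is, $4\pi\int_\Omega|\psi'|^2\leq(\int_{\partial\Omega}|\psi'|)^2$ for smooth Jordan domains $\Omega$, gives (i). For other domains one fills in the holes. The map $\psi\circ\chi$ is a local isometry to the plane, so its composition with the exponential map at any point is an affine isometry. This gives (ii).

On $N$ write $ds^2+dt^2=e^{2q}g_0$. The function $q=-v\circ\chi-\log|\chi'|$ is harmonic and vanishes for $t=T$. Let $p$ be a point with $t=T/2$ and put $z=\chi(p)$. For $p'\in\partial\Sigma$ the disc of radius $T/4$ about $p'$ in the cylinder is embedded and misses $p$. Koebe's one-quarter theorem gives $|z-\chi(p')|\geq T|\chi'(p')|/16$. The Poisson integral at $z$ of the function $z'\mapsto\log|z-z'|$ on $S^1$ is $\log(1-|z|^2)$. Therefore
$$e^{v(z)}\geq\frac{T}{16(1-|z|^2)}.$$
Koebe's distortion theorem, applied along the vertical segment from $p$ to $\partial\Sigma$, shows that $1-|z|$ is at most a universal multiple of $T|\chi'(p)|$. Thus $q\leq C_0$ on $\{t=T/2\}$ with $C_0$ universal. By the maximum principle, $q\leq2C_0(T-t)/T$ for $t\geq T/2$. Hence $e^{2q}\leq1+\eta$ on $\{t\geq t_1\}$ for some $t_1=t_1(\eta,T)\in[T/2,T)$, and (iii) holds whenever $3\rho_*\sqrt{1+\eta}<T-t_1$.
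\end{proof}

\section{Linear and quadratic isoperimetric inequalities}\label{sec:max}

The goal of this section is Theorem~\ref{thm:octave}. We keep the notation of Section~\ref{sec:collar}.

\subsection{The linear case}

In this subsection we use the expanding collar, assume $L\geq1$, and form $H_\rho$ with the Poincar\'e metric on the interior of $\Sigma$.

\begin{lem}\label{lem:linear}
There is a universal constant $C_1$ such that the following holds. If $0<\rho_0\leq1$ and $\Fill(c)>C_1L/\rho_0^2$ then there is $\rho<\rho_0$ such that $H_\rho$ attains its maximum and this maximum equals $1.05$.
\end{lem}

\begin{proof}
By the Schwarz lemma, the curve $\{t=T/2\}$ has Poincar\'e length at most $4L/T$. The disc it bounds contains $D$ and has Poincar\'e area at most $4L/T$. Hence the $1$-neighborhood of $D$ has Poincar\'e area at most $C'L$, with $C'$ universal. Integrating $H_{\rho_0}$ over this neighborhood gives
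$$\frac{\pi\rho_0^2}{2}\cdot\mu(D)\leq C'L\cdot\sup H_{\rho_0}.$$
So $\sup H_{\rho_0}>1.05$ if $C_1$ is large. As $\mu$ is finite, $H_\rho$ tends to $0$ at $\partial\Sigma$, uniformly for $\rho\leq1$. Thus $\max H_\rho$ exists and is continuous in $\rho$. It tends to $0$ with $\rho$ because $g$ is bounded. The intermediate value theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:octave}(i)]
We may assume that $r_0=\sqrt{4\pi}$ and $\theta\geq0.99$. Put $\rho_0=\rho_1\sqrt{1-\theta}$. Then $\cosh\rho_0\leq2-\theta<1/\theta$. Choose $\varepsilon\leq0.005$ with $\varepsilon<1-\theta\cosh\rho_0$.

Suppose that $\Fill(c)>C_1L/\rho_0^2$ and let $\rho$ be as in Lemma~\ref{lem:linear}. For $x$ near a maximum point of $H_\rho$, the disc $B=B(x,\rho)$ satisfies $1.04<\mu(B)\leq3.885$ by Lemma~\ref{lem:cover}. By Lemma~\ref{lem:window},
$$\frac{\ell_g(\partial B)^2}{4\pi}\geq\frac{\mu(B)-\varepsilon}{\theta}>\cosh\rho\cdot\mu(B).$$
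Lemma~\ref{lem:Laplace} now gives $\Delta H_\rho>0$ almost everywhere near a maximum point, which is impossible. Hence $\Fill(c)\leq C_1\rho_1^{-2}L/(1-\theta)$.
\end{proof}

\subsection{The quadratic case}

We now allow either collar and form $H_\rho$ with the flat metric $g_0$. Write $g=fg_0$ and let $\Sigma_r$ be the set of points at $g_0$-distance greater than $r$ from $\partial\Sigma$. The next proposition says that a filling of too large area contains a disc of controlled area which violates the Euclidean isoperimetric inequality.

\begin{prop}\label{prop:max}
Let $\rho_*,b,\varepsilon'>0$ and $0<\tau\leq b/100$. Suppose that
\begin{enumerate}
\item $f\leq\frac{2(b-\tau)}{\pi\rho_*^2}$ outside $\Sigma_{3\rho_*}$,
\item $\mu(\Sigma_{2\rho_*})>\frac{2b}{\pi\rho_*^2}\cdot\frac{L^2}{4\pi}$,
\item $\varepsilon'\mu(\Sigma)<\tau(b-\tau)$.
\end{enumerate}
Then there are $\rho\in(0,\rho_*)$ and $x\in\Sigma_{2\rho_*}$ such that $H_\rho\leq b$ on $\Sigma_{\rho_*}$ and such that $B=B(x,\rho)$ satisfies
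\begin{equation}\label{eq:size}
b-\tau<H_\rho(x)\leq\mu(B)\leq3.7\,b
\end{equation}
and
\begin{equation}\label{eq:violation}
\mu(B)>\frac1{4\pi}\cdot\ell_g(\partial B)^2+\varepsilon'.
\end{equation}
\end{prop}

\begin{proof}
Let $m(\rho)$ be the maximum of $H_\rho$ on the closure of $\Sigma_{\rho_*}$. It is continuous and tends to $0$ with $\rho$. The integral of $H_{\rho_*}$ over $\Sigma_{\rho_*}$ is at least $\frac{\pi\rho_*^2}2\mu(\Sigma_{2\rho_*})$. By (ii) and Proposition~\ref{prop:flatmetric}(i), we get $m(\rho_*)>b$. Fix $\rho<\rho_*$ with $m(\rho)=b$.

By (i) we have $H_\rho\leq b-\tau$ wherever the distance to $\partial\Sigma$ lies in $[\rho_*,2\rho_*]$. Put $F:=H_\rho-(b-\tau)$ and $V:=\{x\in\Sigma_{2\rho_*}:F(x)>0\}$. Then $V$ is open, $F$ vanishes on $\partial V$, and $\max_VF=\tau$. Every $x\in V$ satisfies \eqref{eq:size} by Lemma~\ref{lem:cover}. Integrating $H_\rho$ over $V$ bounds its $g_0$-area:
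\begin{equation}\label{eq:V}
|V|\leq\frac{\pi\rho^2\mu(\Sigma)}{2(b-\tau)}.
\end{equation}

Suppose that \eqref{eq:violation} fails for all $x\in V$. Then $\Delta F\geq-\beta$ on $V$ with $\beta=4\varepsilon'/\rho^2$, by Lemma~\ref{lem:Laplace}. We use Stampacchia's truncation argument. For $0\leq a<\tau$ let $V_a=V\cap\{F>a\}$ and $I(a)=\int_V(F-a)_+$. Testing with $(F-a)_+$ gives $\int_{V_a}|\nabla F|^2\leq\beta I(a)$. The isoperimetric inequality for $g_0$ yields the Sobolev inequality $\sqrt{4\pi}\,\|h\|_2\leq\|\nabla h\|_1$ for compactly supported $h$. Applying it together with the Cauchy--Schwarz inequality twice, we get $I(a)\leq|V_a|\sqrt{\beta I(a)/4\pi}$, that is,
$$\sqrt{I(a)}\leq\sqrt{\beta/4\pi}\cdot|V_a|.$$
Since $I'(a)=-|V_a|$ almost everywhere, $\sqrt I$ decreases at a rate of at least $\sqrt{\pi/\beta}$ on $(0,\tau)$. Therefore
$$\tau\leq\sqrt{\beta I(0)/\pi}\leq\frac{\beta|V|}{2\pi}\leq\frac{\varepsilon'\mu(\Sigma)}{b-\tau}$$
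by \eqref{eq:V}. This contradicts (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:octave}(ii) and (iii)]
Let $r_0=\sqrt{4\pi}$ and $\theta\geq1$. Suppose that
$$\Fill(c)>CL^2\qquad\text{and}\qquad(\theta-1)\Fill(c)<r_0^2/C,$$
where $C$ is a large universal constant. Then $\theta<1+C^{-2}\leq1.005$. Use the expanding collar with $\varepsilon\leq0.005$, so that $\mu(\Sigma)\leq2\Fill(c)$. Apply Proposition~\ref{prop:flatmetric}(iii) with $\eta=1$ and decrease the universal number $\rho_*$ until $4\pi\rho_*^2\leq1$. Then $D\subset\Sigma_{3\rho_*}$, and $f\leq8$ outside $\Sigma_{3\rho_*}$.

Put $b=1.05$, $\tau=0.01$ and $\varepsilon'=4(\theta-1)+\varepsilon$. The hypotheses of Proposition~\ref{prop:max} hold if $C$ is large and $\varepsilon$ is small in terms of $\Fill(c)$. The resulting disc satisfies $1.04<\mu(B)\leq3.885$, and $\ell_g(\partial B)^2/4\pi<4$ by \eqref{eq:violation}. Lemma~\ref{lem:window} gives
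$$\mu(B)\leq\frac\theta{4\pi}\ell_g(\partial B)^2+\varepsilon\leq\frac1{4\pi}\ell_g(\partial B)^2+\varepsilon',$$
contradicting \eqref{eq:violation}.
\end{proof}

\section{Curves entering a flat collar}\label{sec:Dido}

The expanding collar costs a definite factor, so Theorem~\ref{thm:main} requires the flat one. In this section we prove an approximate substitute for Lemma~\ref{lem:window} in that case.

Let $X_n$ be proper, geodesic metric spaces with
\begin{equation}\label{eq:Xn}
\delta_{X_n}(r)\leq\frac{r^2}{4\pi}\qquad\text{for all } r\in[1/n,n].
\end{equation}
Then $\delta_{X_n}(r)\leq\frac{r^2}{4\pi}+n^{-2}$ for all $r\leq n$. By Theorem~\ref{thm:Wenger}, every ultralimit $X_\omega$ of this sequence or of a subsequence is $\CAT(0)$. Let $c_n$ be closed unit speed curves in $X_n$ with finite filling areas and lengths $L_n\to\infty$. Assume that for some $m_n\to\infty$ we have
\begin{equation}\label{eq:straight}
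d(c_n(s),c_n(s'))\geq|s-s'|-1/m_n\qquad\text{whenever }|s-s'|\leq m_n.
\end{equation}
Apply Proposition~\ref{prop:filling} to $c_n$, with the flat collar and any $\varepsilon_n>0$. Call the results $\Sigma^n$, $U_n$, $g_n$ and $\mu_n$. For a closed Lipschitz curve $\sigma$ in $\Sigma^n$ put
$$\mathcal A_n(\sigma):=\Fill(U_n\circ\sigma)+\int_\sigma\alpha.$$
Every smooth disc $B$ satisfies
\begin{equation}\label{eq:muA}
\mu_n(B)\leq\mathcal A_n(\partial B)+\varepsilon_n.
\end{equation}
If a path between two points of $\sigma$ splits $\sigma$ into closed curves $\sigma_1,\sigma_2$, then
\begin{equation}\label{eq:subadd}
\mathcal A_n(\sigma)\leq\mathcal A_n(\sigma_1)+\mathcal A_n(\sigma_2).
\end{equation}

\begin{prop}\label{prop:Dido}
For all $R,\kappa>0$ and all sufficiently large $n$, every closed Lipschitz curve $\sigma$ in $\Sigma^n$ with $\ell_{g_n}(\sigma)\leq R$ satisfies
$$\mathcal A_n(\sigma)\leq\frac1{4\pi}\cdot\ell_{g_n}(\sigma)^2+\kappa.$$
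\end{prop}

We first prove a lemma, by a simple variant of the discretization in \cite[Sections 4 and 5]{Wen19}.

\begin{lem}\label{lem:usc}
Let $\gamma_n\colon S^1\to X_n$ be $\lambda$-Lipschitz curves through the basepoints, with ultralimit $\gamma$. Let $Q$ and $F$ be associated with $\gamma$ as in Theorem~\ref{thm:Reshetnyak}. Then $\lim_\omega\Fill(\gamma_n)\leq|Q|$.
\end{lem}

\begin{proof}
Write $\gamma=F\circ\beta$, where $\beta$ is a weakly monotone $\lambda$-Lipschitz parametrization of the boundary curve of $Q$. Let $z_1,\dots,z_m\in S^1$ be equally spaced and let $P\subset Q$ be the convex hull of the points $\beta(z_j)$. Assume first that $P$ has interior points.

Given $\kappa>0$, we can divide $P$ into finitely many convex polygons whose squared perimeters add up to at most $4\pi(|P|+\kappa)$. Indeed, by Vitali's theorem, finitely many disjoint regular polygons with many sides cover all of $P$ except a set of arbitrarily small area. Triangulate the rest and cut it along a square grid. As the mesh tends to $0$, the sum of the squared perimeters of these pieces tends to $16$ times their total area.

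Count the $\beta(z_j)$ among the vertices of the subdivision. For every vertex $x$ choose a sequence of points in $X_n$ representing $F(x)$, and join the points belonging to adjacent vertices by geodesics. The boundary of each cell gives a loop in $X_n$ whose length has ultralimit at most the perimeter of the cell. The loop $\gamma_n'$ given by $\partial P$ therefore satisfies $\lim_\omega\Fill(\gamma'_n)\leq|Q|+\kappa$. If $P$ is a segment or a point, the same construction gives a loop $\gamma_n'$ which runs back and forth along a path and has filling area $0$.

Finally, join $\gamma_n(z_j)$ to the corresponding vertex of $\gamma'_n$ by a geodesic. This yields $m$ loops between $\gamma_n$ and $\gamma_n'$, each of length at most $4\pi\lambda/m$ in the limit. Hence $\lim_\omega\Fill(\gamma_n)\leq|Q|+\kappa+4\pi\lambda^2/m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Dido}]
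Suppose that curves $\sigma_n$ violate the inequality along a subsequence. If $\sigma_n$ lies in the part $\{t>0\}$ of the collar and $L_n>R$, then it lifts to a closed curve in the strip $\R\times[0,1]$. In this case $\Fill(U_n\circ\sigma_n)=0$, and $\int_{\sigma_n}\alpha=\int t\,ds$ is the signed area of the lift. The planar isoperimetric inequality excludes this case.

So the part of $\sigma_n$ in $\{t>0\}$ consists of countably many arcs with endpoints on $\{t=0\}$. We call them excursions and lift them to the strip. An excursion of length $l$ contributes at most $l^2$ to $\int_{\sigma_n}\alpha$. Thus the excursions shorter than $\kappa/2R$ contribute at most $\kappa/2$ in total.

After passing to a subsequence, the number $k$ of the remaining excursions is independent of $n$. We may also assume that their lengths converge to numbers $l_i$ and that, after horizontal translations, they converge uniformly to curves $e_1,\dots,e_k$. Let $d_i$ be the distance between the endpoints of $e_i$. As the lengths are bounded, the integrals of $\alpha$ over these excursions converge to $a_i:=\int_{e_i}t\,ds$.

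Modify $U_n\circ\sigma_n$ by replacing the image of each of these $k$ excursions by the image of the horizontal segment between its endpoints. This does not change the filling area. Let $\gamma_n$ be the resulting curve, parametrized with constant speed, and let $\gamma$ be the ultralimit. Then
$$\ell(\gamma)+\sum_i(l_i-d_i)\leq\lim\nolimits_\omega\ell_{g_n}(\sigma_n)=:l.$$
By \eqref{eq:straight}, the curve $\gamma$ contains non-overlapping geodesic arcs of lengths $d_i$. Let $Q$ and $F$ be as in Theorem~\ref{thm:Reshetnyak}. Since $F$ is $1$-Lipschitz, these arcs correspond to straight segments in the boundary curve of $Q$. Replace the $i$-th segment by a congruent copy of $e_i$, reflected if necessary. We obtain a closed planar curve of length at most $l$ and signed area $|Q|+\sum|a_i|$. By Lemma~\ref{lem:usc} and the planar isoperimetric inequality,
$$\lim\nolimits_\omega\mathcal A_n(\sigma_n)\leq|Q|+\sum_i|a_i|+\frac\kappa2\leq\frac{l^2}{4\pi}+\frac\kappa2.$$
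This contradicts the choice of the $\sigma_n$.
\end{proof}

\section{The main result and its consequences}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the theorem fails, with $4\eta$ in place of $\eta$. After rescaling, we find proper, geodesic, simply connected spaces $X_n$ satisfying \eqref{eq:Xn} and closed curves in $X_n$ of lengths $l_n>n$ whose filling areas are finite and exceed $\frac{1+4\eta}{4\pi}l_n^2$. Throughout, $n$ is large.

\smallskip\noindent\emph{Step 1: Straightening the curves.}
Put $m_n=n^{1/4}$. As long as possible, replace a subarc of length at most $m_n$ by a geodesic in such a way that the length drops by at least $1/m_n$. There are at most $l_nm_n$ such steps. Each changes the filling area by at most $\delta_{X_n}(2m_n)\leq m_n^2$, so the total change is at most $l_nm_n^3\leq l_n^2/m_n$. The filling area thus stays above $\frac{1+3\eta}{4\pi}l_n^2$, and so the length stays above $n$. We arrive at curves $c_n$ of lengths $L_n>n$ which satisfy \eqref{eq:straight} and
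$$\frac{1+3\eta}{4\pi}\cdot L_n^2<\Fill(c_n)<\infty.$$

\smallskip\noindent\emph{Step 2: An almost maximum where the collar is attached.}
Take $\rho_*$ from Proposition~\ref{prop:flatmetric}(iii) for $\eta$ and $T=1$. Put
$$b=(1+2\eta)\frac{\pi\rho_*^2}2,\qquad b'=(1+\eta)\frac{\pi\rho_*^2}2,\qquad\tau_n=\frac1n.$$
Choose $\varepsilon_n\to0$ with $\varepsilon_n(\Fill(c_n)+1+L_n)<\tau_n(b-\tau_n)$ and use the notation of Section~\ref{sec:Dido}. Proposition~\ref{prop:max} applies with $\varepsilon'=\varepsilon_n$ and gives $\rho_n$, $x_n$ and a closed disc $B_n$ satisfying \eqref{eq:size} and \eqref{eq:violation}.

The disc $B_n$ meets the circle $\{t=0\}$. Indeed, it cannot lie in $\{t>0\}$, by \eqref{eq:violation} and the planar isoperimetric inequality. Suppose that it lies in $D$. The length $l=\ell_{g_n}(\partial B_n)$ is bounded independently of $n$, so Proposition~\ref{prop:filling} and \eqref{eq:Xn} give $\mu_n(B_n)\leq\frac1{4\pi}\max\{l,1/n\}^2+\varepsilon_n$. This contradicts \eqref{eq:violation} if $l\geq1/n$ and \eqref{eq:size} otherwise.

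\smallskip\noindent\emph{Step 3: Blowing up.}
Put $d_n=(\dist(x_n,\partial\Sigma^n)-2\rho_*)/\rho_n$, the distance being taken in the flat metric. Rescale the flat metric by $1/\rho_n$ and identify the ball of radius $d_n+2$ about $x_n$ with a Euclidean disc centered at $0$. We do not rescale $g_n$ or $\mu_n$. The function $H_{\rho_n}$ becomes the function $H_1$ of $\mu_n$, which we denote by $H^n$.

We have $H^n\leq b$ on $B(0,d_n+1)$ and $H^n(0)\to b$. By Lemma~\ref{lem:cover}, unit discs $B$ with center in $B(0,d_n+\frac12)$ have $\mu_n(B)\leq6b$. So $H^n$ is $12b$-Lipschitz on $B(0,d_n+\frac12)$. Moreover,
$$\ell_{g_n}(\partial B)^2-4\pi\mu_n(B)\geq-o(1)$$
uniformly for these discs. This is trivial if $\ell_{g_n}(\partial B)^2\geq24\pi b$, and otherwise follows from \eqref{eq:muA} and Proposition~\ref{prop:Dido}.

Pass to a subsequence such that $d_n\to d\in[0,\infty]$ and $H^n$ converges locally uniformly on $B(0,d+\frac12)$. The limit is subharmonic by Lemma~\ref{lem:Laplace} and has its maximum $b$ at $0$. It is therefore constant. There is a point $y_n$ with $|y_n|=d_n$ whose distance from $\partial\Sigma^n$ before rescaling is $2\rho_*$. By the choice of $\rho_*$ we have $H^n(y_n)\leq b'<b$. Hence $d=\infty$, and $H^n\to b$ locally uniformly on $\R^2$.

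\smallskip\noindent\emph{Step 4: The collar provides a shortcut.}
Fix a large $R$ and let $n$ be large in terms of $R$. Implied constants depend only on $b$. By Fubini's theorem, $\frac\pi2\mu_n(B(y,r))$ lies between the integrals of $H^n$ over $B(y,r-1)$ and $B(y,r+1)$. Thus
\begin{equation}\label{eq:growth}
\mu_n(B(y,r))=2br^2+O(r)\qquad\text{for }|y|\leq3R\text{ and }2\leq r\leq2R.
\end{equation}
Let $f_n$ be the density of $\mu_n$ in our coordinates.

By Step 2 there is a point $p\in\{t=0\}$ with $|p|\leq1$. The vertical segment $\gamma$ of the collar from $p$ to $\partial\Sigma^n$ has $g_n$-length $1$. Since $d_n\to\infty$, it contains a point $p'$ with $|p-p'|=2R$. Let $y$ be the Euclidean midpoint of $p$ and $p'$. By \eqref{eq:growth} there is a disc $B$ with center $y$ and radius in $[R,R+\sqrt R]$ such that
$$\int_{\partial B}f_n\leq4bR+O(\sqrt R).$$
By \eqref{eq:growth} and the Cauchy--Schwarz inequality there are also circles about $p$ and $p'$, with radii in $[2\sqrt R,3\sqrt R]$, of $g_n$-length $O(\sqrt R)$. Each of them meets both $\gamma$ and $\partial B$. Hence two points of $\partial B$, within Euclidean distance $3\sqrt R$ of $p$ and $p'$ respectively, are joined by a path of $g_n$-length $O(\sqrt R)$.

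These points divide $\partial B$ into two arcs of Euclidean length $\pi R+O(\sqrt R)$. By the Cauchy--Schwarz inequality, the $g_n$-lengths $\lambda_1,\lambda_2$ of the arcs satisfy
$$\lambda_1^2+\lambda_2^2\leq\bigl(\pi R+O(\sqrt R)\bigr)\int_{\partial B}f_n\leq4\pi bR^2+O(R^{3/2}).$$
Now \eqref{eq:muA}, \eqref{eq:subadd} and Proposition~\ref{prop:Dido} give
$$\mu_n(B)\leq\frac1{4\pi}\sum_{i=1}^2\bigl(\lambda_i+O(\sqrt R)\bigr)^2+1\leq bR^2+O(R^{3/2}).$$
But $\mu_n(B)\geq2bR^2-O(R)$ by \eqref{eq:growth}. For large $R$ this is a contradiction.
\end{proof}

We turn to the corollary. The use of circumcenters to contract Rips complexes is a familiar device, compare \cite{Zar22}, \cite{DMS25}.

\begin{proof}[Proof of Corollary~\ref{cor:CAT}]
Normalize $r_0=1$. Let $X_n$ be proper, geodesic, simply connected spaces satisfying \eqref{eq:window} with $K=K_n\to\infty$, and let $t_n\geq K_n$. By Theorem~\ref{thm:main}, the Dehn function of the rescaled space $t_n^{-1}X_n$ is at most $\frac{1+\eta_n}{4\pi}(r^2+K_n^{-2})$ for all $r$, where $\eta_n\to0$. So all ultralimits of $(t_n^{-1}X_n)$ are $\CAT(0)$, by Theorem~\ref{thm:Wenger}. If (i) failed for every $K$, we could take for $t_n$ the perimeters of offending triangles. Their ultralimit would be a geodesic triangle which is not $\CAT(0)$. This proves (i).

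For every finite non-empty $S\subset X$ choose a point $z(S)$ minimizing $y\mapsto\max_{x\in S}d(x,y)$. We claim that for large $K$, all $t\geq K$, and all finite sets $\emptyset\neq S\subset S'$ of diameter at most $t$ we have
\begin{equation}\label{eq:centers}
\max_{x\in S'}d(x,z(S'))\leq0.8\,t\qquad\text{and}\qquad d(z(S),z(S'))\leq0.8\,t.
\end{equation}
Otherwise, pass to an ultralimit of rescaled counterexamples. We get sets $S\subset S'$ of diameter at most $1$ in a complete $\CAT(0)$-space. The limits $z,z'$ of the chosen points are their circumcenters, and one of the two quantities in \eqref{eq:centers} is at least $0.8$. However, $S'$ has circumradius at most $1/\sqrt2$ by Jung's theorem for $\CAT(0)$-spaces \cite{LS97}. Moreover, the uniform convexity of $y\mapsto\sup_{x\in S}d(x,y)^2$ gives $d(z,z')^2\leq\sup_{x\in S}d(x,z')^2\leq\frac12$. This proves the claim.

Let $P$ be the union of all $P_t(X)$, which is a full simplex. Triangulate $P\times[0,1]$ in the standard way, with $P$ at the bottom and its barycentric subdivision at the top. Every simplex is then a face of one which is spanned by a simplex $S_0$ at the bottom and the barycenters of a chain $S_0\subset\dots\subset S_k$ at the top. Sending the barycenter of $S$ to $z(S)$ defines a homotopy of $P$ starting at the identity. By \eqref{eq:centers}, for every $t\geq K$ this homotopy preserves $P_t(X)$ and moves it into $P_{0.8t}(X)$. Thus $P_t(X)\hookrightarrow P_{1.25t}(X)$ is a homotopy equivalence for every $t\geq K$. Since $P$ is contractible, (ii) follows.

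For (iii), let $O$ be an orbit and suppose that it is $a$-dense in $X$. The group acts on $P_t(O)$ with finite stabilizers and finitely many orbits of simplices. For $t\geq K$ the inclusion $P_t(O)\hookrightarrow P_{t+2a}(O)$ factors through $P_t(X)$ and is therefore null-homotopic. By Brown's criterion \cite{Bro87}, the group is of type $F_\infty$.
\end{proof}

The flat plane is obtained by rescaling at a maximum point, in the spirit of Brody's lemma \cite{Brd78}.

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Let $r_0=\sqrt{4\pi}$ and suppose that $\pi_1(M)$ is not hyperbolic. Then $X$ admits no linear isoperimetric inequality \cite{Gro87}, so there are closed curves $c_n$ of lengths $L_n\geq1$ with $\Fill(c_n)/L_n\to\infty$. Apply Proposition~\ref{prop:filling}, with the expanding collar and $\varepsilon_n\to0$, to get $U_n$ and $\mu_n$. Write $D_n$ and $N_n$ for the two parts of the disc. By Lemma~\ref{lem:linear} there are $\rho_n\to0$ such that the hyperbolic function $H_{\rho_n}$ has maximum $b=1.05$, attained at a point $x_n$. Rescale the Poincar\'e metric by $1/\rho_n$ and choose conformal coordinates centered at $x_n$ in which the rescaled metrics converge smoothly to the Euclidean metric on compact subsets of $\R^2$.

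\smallskip\noindent\emph{Step 1: The limit measure.}
Unit discs have mass at most $6b$ by Lemma~\ref{lem:cover}. So a subsequence of $(\mu_n)$ converges weakly to a measure $\mu$ on $\R^2$. For $s\leq1$ the functions $H_{s\rho_n}$ converge locally uniformly to the Euclidean function $H_s$ of $\mu$, and $H_s\leq H_1\leq b=H_1(0)$.

Let $s\in[0.998,1]$, so that $k_1-k_s\leq0.004$ for the Euclidean kernels. Let $x$ range over a compact subset of $\{H_1>1.04\}$. For large $n$, Lemma~\ref{lem:cover} then gives $1.02<\mu_n(B(x,s))\leq3.885$. Lemmas~\ref{lem:Laplace} and \ref{lem:window} yield, in the rescaled metric,
\begin{equation}\label{eq:limit-sub}
\frac{2(\cosh(s\rho_n)-1)}{\rho_n^2}\cdot\Delta H_{s\rho_n}(x)\geq\frac{\mu_n(B(x,s)\cap N_n)}{250}-o(1).
\end{equation}
Thus $H_s$ is subharmonic on $\{H_1>1.04\}$. By the strong maximum principle $H_1\equiv b$. Each $H_s$ is then bounded and subharmonic on $\R^2$, hence constant. Testing \eqref{eq:limit-sub} against cutoff functions shows that $\mu_n(E\cap N_n)\to0$ for every bounded set $E$.

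The measure $\mu$ is a tempered distribution. The Fourier transform $\hat k$ of the kernel $k_1$ is radial, real analytic and not identically zero. So for every $\xi\neq0$ there is $s\in[0.998,1]$ with $\hat k(s\xi)\neq0$. Since all $H_s$ are constant, the Fourier transform of $\mu$ is supported at the origin. Thus $\mu$ has a polynomial density. As unit discs have bounded mass, this density is a constant $\lambda^2>0$.

\smallskip\noindent\emph{Step 2: The limit map.}
The square of the pointwise Lipschitz constant of $U_n$ is almost everywhere at most the density of $\mu_n$. So the maps $U_n$ have locally bounded energy. After composing with deck transformations, a subsequence converges in $L^2_{\rm loc}$ to a map $u\colon\R^2\to X$, by the Poincar\'e inequality and Rellich's theorem \cite[Theorem 1.13]{KS93}. By weak lower semicontinuity, $|\nabla(h\circ u)|\leq\lambda$ almost everywhere for each $1$-Lipschitz function $h$ on $X$. Hence $u$ has a $\lambda$-Lipschitz representative.

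For almost every $r$, by Fatou's lemma, a subsequence of $(U_n)$ converges to $u$ uniformly and with bounded lengths on the boundary of the Euclidean disc $B=B(0,r)$. The geodesic homotopies between these curves and their limit have areas tending to $0$. Proposition~\ref{prop:filling}(iii) now gives
$$\lambda^2\pi r^2=\lim\mu_n(B\cap D_n)\leq\Fill(u|_{\partial B})\leq\Area(u|_B)\leq\lambda^2\pi r^2.$$
Thus $du$ is almost everywhere $\lambda$ times a linear isometry, and $u$ minimizes area on every disc. Being conformal, $u$ also minimizes the Dirichlet energy among Lipschitz maps with the same boundary values. It is therefore harmonic and smooth. After rescaling the domain, $u$ is an isometric minimal immersion.

\smallskip\noindent\emph{Step 3: The plane is totally geodesic.}
Let $B\subset\R^2$ be a round disc with circumference $l_0\in(r_0,2r_0)$ and let $B'$ be a larger concentric disc. Let $\xi$ be a smooth normal field along $u$ with compact support in $B'$. Put $u_t=\exp_u(t\xi)$ and $l_t=\ell(u_t|_{\partial B})$. Since $u$ is minimal and $\xi$ is normal, $\Area(u_t|_{B'\setminus B})=|B'\setminus B|+O(t^2)$. Hence \eqref{eq:octave} gives
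$$|B'|=\Fill(u|_{\partial B'})\leq|B'\setminus B|+\frac{l_t^2}{4\pi}+O(t^2),$$
that is, $l_t^2\geq l_0^2-O(t^2)$. So the first variation of length vanishes:
$$\int_{\partial B}\langle{\rm II}(e,e),\xi\rangle=0,$$
where $e$ is the unit tangent of $\partial B$ and ${\rm II}$ is the second fundamental form of $u$. As $\xi$ and the center of $B$ are arbitrary, ${\rm II}=0$.
\end{proof}

It remains to show that the constant $\frac1{4\pi}$ in Theorems~\ref{thm:octave}(ii) and \ref{thm:main} cannot be increased, however long the interval.

\begin{prop}\label{prop:optimal}
For all $\theta>1$ and $R>0$ there is a closed Riemannian $3$-manifold whose universal cover $X$ satisfies $\delta_X(r)\leq\frac\theta{4\pi}r^2$ for all $r\leq R$ and has exponential Dehn function.
\end{prop}

\begin{proof}
Take a closed manifold modelled on ${\rm Sol}$. Its universal cover has exponential Dehn function, see \cite[Section 8.1]{ECH92}. After multiplying the metric by a large constant, the exponential map at every point is $\theta^{1/4}$-biLipschitz on the ball of radius $R$. A loop of length $r\leq R$ can then be filled in normal coordinates with area at most $\theta r^2/4\pi$.
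\end{proof}

\begin{thebibliography}{99}

\bibitem{BR33} E.~F.~Beckenbach and T.~Rad\'o, \emph{Subharmonic functions and surfaces of negative curvature}, Trans. Amer. Math. Soc. 35 (1933).

\bibitem{BH99} M.~R.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{Brd78} R.~Brody, \emph{Compact manifolds and hyperbolicity}, Trans. Amer. Math. Soc. 235 (1978).

\bibitem{Bro87} K.~S.~Brown, \emph{Finiteness properties of groups}, J. Pure Appl. Algebra 44 (1987).

\bibitem{Car21} T.~Carleman, \emph{Zur Theorie der Minimalfl\"achen}, Math. Z. 9 (1921).

\bibitem{Cou13} R.~Coulon, \emph{Small cancellation theory and Burnside problem}, arXiv:1302.6933.

\bibitem{Cre22} P.~Creutz, \emph{Plateau's problem for singular curves}, Comm. Anal. Geom. 30 (2022).

\bibitem{DG08} T.~Delzant and M.~Gromov, \emph{Courbure m\'esoscopique et th\'eorie de la toute petite simplification}, J. Topol. 1 (2008).

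\bibitem{DMS25} M.~G.~Durham, Y.~Minsky and A.~Sisto, \emph{Asymptotically CAT(0) spaces, Z-structures, and the Farrell--Jones conjecture}, preprint, 2025.

\bibitem{ECH92} D.~B.~A.~Epstein et al., \emph{Word processing in groups}, Jones and Bartlett, 1992.

\bibitem{FW20} M.~Fitzi and S.~Wenger, \emph{Morrey's $\varepsilon$-conformality lemma in metric spaces}, Proc. Amer. Math. Soc. 148 (2020).

\bibitem{Gro87} M.~Gromov, \emph{Hyperbolic groups}, in: Essays in group theory, Springer, 1987.

\bibitem{Gro01} M.~Gromov, \emph{Mesoscopic curvature and hyperbolicity}, Contemp. Math. 288 (2001).

\bibitem{IW26} T.~Ikonen and S.~Wenger, \emph{Ultralimits of Sobolev maps and stability of Dehn functions}, arXiv:2603.05246.

\bibitem{Iva09} S.~V.~Ivanov, \emph{Volumes and areas of Lipschitz metrics}, St. Petersburg Math. J. 20 (2009).

\bibitem{Kir94} B.~Kirchheim, \emph{Rectifiable metric spaces: local structure and regularity of the Hausdorff measure}, Proc. Amer. Math. Soc. 121 (1994).

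\bibitem{KS93} N.~J.~Korevaar and R.~M.~Schoen, \emph{Sobolev spaces and harmonic maps for metric space targets}, Comm. Anal. Geom. 1 (1993).

\bibitem{LS97} U.~Lang and V.~Schroeder, \emph{Jung's theorem for Alexandrov spaces of curvature bounded above}, Ann. Global Anal. Geom. 15 (1997).

\bibitem{LW18} A.~Lytchak and S.~Wenger, \emph{Isoperimetric characterization of upper curvature bounds}, Acta Math. 221 (2018).

\bibitem{Oll04} Y.~Ollivier, \emph{Sharp phase transition theorems for hyperbolicity of random groups}, Geom. Funct. Anal. 14 (2004).

\bibitem{Pap96} P.~Papasoglu, \emph{An algorithm detecting hyperbolicity}, in: Geometric and computational perspectives on infinite groups, Amer. Math. Soc., 1996.

\bibitem{Res68} Yu.~G.~Reshetnyak, \emph{Non-expansive maps in a space of curvature no greater than $K$}, Sibirsk. Mat. Zh. 9 (1968).

\bibitem{Sta21} S.~Stadler, \emph{The structure of minimal surfaces in CAT(0) spaces}, J. Eur. Math. Soc. 23 (2021).

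\bibitem{SW25} S.~Stadler and S.~Wenger, \emph{Isoperimetric inequalities vs upper curvature bounds}, Geom. Topol. 29 (2025).

\bibitem{Wen08} S.~Wenger, \emph{Gromov hyperbolic spaces and the sharp isoperimetric constant}, Invent. Math. 171 (2008).

\bibitem{Wen19} S.~Wenger, \emph{Spaces with almost Euclidean Dehn function}, Math. Ann. 373 (2019); arXiv:1707.01398.

\bibitem{Zar22} M.~C.~B.~Zaremsky, \emph{Bestvina--Brady discrete Morse theory and Vietoris--Rips complexes}, Amer. J. Math. 144 (2022).

\end{thebibliography}

\end{document}
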